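\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathsf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sE}{\mathsf E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Optimal regularity for parabolic-hyperbolic equations]{Optimal regularity in time and space for local and nonlocal degenerate parabolic-hyperbolic equations}
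\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal order of Sobolev differentiability is determined for entropy solutions to $\partial_tu+\dv F(u)+L\Phi(u)=S$ with integrable data and force, in every dimension. Here $L$ is a local or nonlocal diffusion of order $a\in(0,2]$, and $\Phi$ may be strongly degenerate. A value of $u$ at which the flux has type $N$ and $\Phi'$ vanishes to order $m-1$ contributes the exponent $\max\{\frac1{N+1},\frac am\}$, and the worst value decides. The proof rests on the dissipation in the $L^1$-contraction between a solution and its translates. The same idea shows that a nondegenerate diffusion of any order maps $L^1$ into $BV$ at the rate of the linear equation, whatever the flux.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We determine how many derivatives in time and space are gained by solutions to
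\begin{equation}\label{eq}
\partial_tu+\dv F(u)+L\Phi(u)=S\quad\text{in }(0,T)\times\R^d,\qquad u(0)=u_0,
\end{equation}
where $u_0\in L^1(\R^d)$ and $S\in L^1((0,T)\times\R^d)$. The functions $F:\R\to\R^d$ and $\Phi:\R\to\R$ are locally Lipschitz and vanish at $0$, and $\Phi$ is nondecreasing. The operator $L$ has order $a\in(0,2]$. It is $-\Delta$ if $a=2$, and otherwise
\[
Lg(x)=\mathrm{p.v.}\int_{\R^d}\big(g(x)-g(x+z)\big)k(z)\dd z,\qquad c|z|^{-d-a}\le k(z)=k(-z)\le C|z|^{-d-a},
\]
with a measurable kernel $k$.

For $F=0$ the optimal regularity was found by Gess \cite{Ges21} and Gess, Sauer and Tadmor \cite{GST20} in the local case, and by Gess and Sauer \cite{GS23} in the nonlocal case. The last paper develops a kinetic framework for \eqref{eq} with convection, but its regularity theory requires $F=0$. With convection, velocity averaging \cite{LPT94,TT07,GL19,Ges21} gives exponents which in general fall short of those suggested by plane waves. The present work closes this gap for \eqref{eq}:

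(1) We obtain the optimal exponent when nonlinear convection and degenerate diffusion act together, in every dimension and for every order $a$.

(2) The diffusion may vanish on whole intervals, and shocks are allowed.

(3) We prove a $BV$ smoothing estimate whose constant does not depend on the flux.

For a compact interval $I=[v_1,v_2]$ we write $u_I:=\max\{v_1,\min\{u,v_2\}\}$. Thus $u_I=u$ if $u$ takes values in $I$. Our hypothesis asks that one of the two mechanisms be active at each value in $I$.

\begin{assumption}\label{ass}
The interval $I$ is divided into finitely many compact intervals. On each piece $I'$, the function $\Phi'$ is monotone and one of the following conditions holds.
\begin{itemize}
\item[$(C_N)$] For some integer $N\ge1$, we have $F\in C^{N+2}(I')$, and $F''(v),\dots,F^{(N+1)}(v)$ span $\R^d$ for every $v\in I'$.
\item[$(D_m)$] For some $m\in(1,\infty)$, we have $|\{v\in I':\Phi'(v)\le\delta\}|\le C\delta^{\frac1{m-1}}$ for all $\delta>0$.
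\end{itemize}
The exponent of the piece is $\frac1{N+1}$ in the first case and $\frac am$ in the second. We denote by $\kappa$ the smallest of these exponents.
\end{assumption}

For smooth fluxes, $(C_N)$ is the nondegeneracy condition of Lions, Perthame and Tadmor with $\alpha=1/N$, see \cite[Section 2.3]{Sil19}. Condition $(D_m)$ is taken from \cite{GS23}.

The proof has to overcome three difficulties.

(1) A bound on the mass of the entropy dissipation is not enough. For Burgers' equation it allows only $\frac13$ of a derivative \cite{DW03}, whereas $\kappa=\frac12$. We use instead the amount by which the $L^1$-distance between $u$ and a translate of $u$ decreases.

(2) The diffusive estimate has to survive a convection term which may be of higher order. In Section \ref{s:int} we show that the decrease just mentioned measures the failure of $\Phi(u)$ to be monotone along short segments. The flux does not enter this estimate.

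(3) In several dimensions, the directions in which convection regularizes least rotate with the value of $u$. In Section \ref{s:hyp} we treat this by an induction on scales and on the dimension. The two mechanisms are joined in Section \ref{s:app}, by splitting the range of $u$ at a level of $\Phi'$ which depends on the length scale.

Our main result is the following. The notion of solution is recalled in Section \ref{s:pre}.

\begin{thm}\label{t:main}
Let Assumption \ref{ass} hold, let $u$ be the solution to \eqref{eq}, and let $\cO\subset\R^d$ be a ball. For all $\sigma_x\in(0,\kappa)$ and $\sigma_t\in(0,\min\{\kappa,1\})$,
\begin{equation}\label{main}
\|u_I\|_{L^1(0,T;W^{\sigma_x,1}(\cO))}+\|u_I\|_{W^{\sigma_t,1}(0,T;L^1(\cO))}\lesssim1+\|u_0\|_{L^1_x}+\|S\|_{L^1_{t,x}}.
\end{equation}
The constant depends only on $d,T,\cO,L,\sigma_x,\sigma_t$ and the restrictions of $F$ and $\Phi$ to $I$.
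\end{thm}

For analytic nonlinearities this identifies the critical exponent in all cases. Let $N(v)$ be the least $N$ such that $F''(v),\dots,F^{(N+1)}(v)$ span $\R^d$, and let $m(v)-1$ be the order of vanishing of $\Phi'$ at $v$. Both may be infinite.

\begin{cor}\label{c:main}
Let $F$ and $\Phi$ be real analytic, let $I$ be a compact interval of positive length, and set
\[
\kappa_*:=\min_{v\in I}\ \max\Big\{\frac1{N(v)+1},\ \frac a{m(v)}\Big\}.
\]
Then \eqref{main} holds for $0<\sigma_x<\kappa_*$ and $0<\sigma_t<\min\{\kappa_*,1\}$. For $\sigma_x>\kappa_*$, the first norm in \eqref{main} is unbounded on a bounded set of data.
\end{cor}

The second result concerns nondegenerate diffusion and an arbitrary flux.

\begin{thm}\label{t:bv}
Let $a\in(0,2]$, $S=0$, $\Phi'\ge1$ and $u_0\in L^1(\R^d)$. Then $u(t)\in BV(\R^d)$ for $t>0$, and
\[
|Du(t)|(\R^d)\le Ct^{-1/a}\|u_0\|_{L^1},
\]
where $C$ depends only on $d$ and $L$.
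\end{thm}

For $\Phi(v)=v$ and $a>1$, bounded solutions are smooth if $F$ is smooth \cite{DGV03}. For $a<1$ shocks can form \cite{ADV07}, so that $BV$ cannot be replaced by $W^{1,1}$.

\begin{example}
Let $F(v)=(v^2,\dots,v^{d+1})$ in (i) and (ii). The following exponents are optimal by Proposition \ref{p:opt}.
\begin{itemize}
\item[(i)] For the porous medium nonlinearity $\Phi(v)=|v|^{m-1}v$ and $I=[-1,1]$, we obtain $\kappa=\max\{\frac1{d+1},\frac am\}$.
\item[(ii)] For the strongly degenerate nonlinearity $\Phi(v)=(v-1)_+^2$ and $I=[0,2]$, we obtain $\kappa=\frac1{d+1}$.
\item[(iii)] For a conservation law with a force, that is $\Phi=0$, and a smooth flux with $\max_IN(v)=1/\alpha$, we obtain $\kappa=\frac\alpha{1+\alpha}$. The averaging lemma of \cite{LPT94} gives $\frac\alpha{2+\alpha}$.
\end{itemize}
\end{example}

Optimality refers throughout to the order of differentiability. We do not treat the endpoint, the best integrability exponent, anisotropic diffusion matrices, or the $x$-dependent kernels admitted in \cite{GS23}.

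\medskip
\textbf{Discussion of the literature:}
Entropy solutions to \eqref{eq} go back to Kruzhkov \cite{Kru70}, Carrillo \cite{Car99}, and Cifani and Jakobsen \cite{CJ11}. The kinetic theory is due to \cite{LPT94,CP03,AAO20}. Regularity by averaging was established in \cite{LPT94} and refined for degenerate diffusions in \cite{TT07,Ges21}. Conservation laws with an $L^1$ force were studied by Gess and Lamy \cite{GL19}. For $d=1$ and $F(v)=|v|^{\ell+1}$ they reach $\min\{\frac13,\frac1{\ell+1}\}$, which is the plane wave exponent when $\ell\ge2$.

For $\Phi=0$ and $S=0$, the larger exponent $1/N$ was conjectured in \cite{LPT94}. We refer to \cite{Jab10} for one dimension and to \cite{Jun14,CHJ26} for its sharpness. A proof in several dimensions was announced in the preprint \cite{Pre18}. We need this estimate as a tool. Since we know of no refereed proof, Section \ref{s:hyp} contains a complete and independent one.

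Section \ref{s:hyp} uses the anisotropic scaling and the De Giorgi estimate of Silvestre \cite{Sil19}, the computation behind Perthame's uniqueness proof \cite{Per02}, and Brenier's level set point of view \cite{Bre09}. Lemma \ref{l:zero} is a local form of the Liouville theorem in \cite{DOW03}. The double induction is modelled on decoupling for the moment curve \cite{BDG16}. In Section \ref{s:app}, Step 2 follows Kuznetsov \cite{Kuz76}, and Step 4 is a semigroup version of the averaging lemmata in \cite{GST20,GS23}.

\section{Preliminaries and Notation}\label{s:pre}

We write $X\lesssim Y$ if $X\le CY$, with $C$ independent of the solution and of the scale parameters. The norm of $L^1$ and the total variation of a measure are both denoted by $\|\cdot\|_1$. By $\rho_r$ we mean a standard even mollifier supported in $B_r$. We set
\[
\delta_yg:=g(\cdot+y)-g,\qquad\cD_yg:=|\delta_yg|+|\delta_yg(\cdot+y)|-|\delta_{2y}g|\ge0 .
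\]
Thus $\cD_yg(x)=0$ exactly when $g(x),g(x+y),g(x+2y)$ is a monotone sequence. For nondecreasing, locally Lipschitz $\Psi$,
\begin{equation}\label{layer}
|\delta_y\Psi(g)|=\int\Psi'(v)|\delta_y\1_{g>v}|\dd v,\qquad\cD_y\Psi(g)=\int\Psi'(v)\cD_y\1_{g>v}\dd v .
\end{equation}

We use the following standard theory, see \cite{Car99,CP03} for $a=2$ and \cite{CJ11,EJ14,AAO20} for $a<2$. For \emph{smooth data}, meaning $u_0,S\in C_c^\infty$, there is a unique bounded entropy solution in $C([0,T];L^1)$. It is the $L^1_{\rm loc}$-limit of the solutions to the \emph{regularized problems}, in which $F$ and $\Phi$ are mollified and a small multiple of $\Delta u$ is added to the right-hand side. These solutions are smooth, with bounded and integrable derivatives. Entropy solutions satisfy
\begin{equation}\label{contr}
\sup_{t\le T}\|u(t)-\tilde u(t)\|_1\le\|u_0-\tilde u_0\|_1+\|S-\tilde S\|_1 .
\end{equation}
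For $L^1$ data, \emph{the solution} is defined by continuous extension. This is the usual construction of the kinetic solution, and by \eqref{contr} it agrees with any bounded entropy solution having the same data. We abbreviate
\[
\sE:=1+\|u_0\|_1+\|S\|_1 .
\]

\begin{lem}\label{l:q}
For smooth data and every $v\in\R$,
\[
\partial_t(u-v)_++\dv\big[\1_{u>v}(F(u)-F(v))\big]+L(\Phi(u)-\Phi(v))_+=-q_v\quad\text{in }(0,T)\times\R^d,
\]
where $q_v$ is a measure with $q_v\ge-|S|$ and $\|q_v\|_1\le3\sE$.
\end{lem}
\begin{proof}
The lower bound is Kato's inequality for the regularized problems, and it passes to the limit. Subtract from the three functions on the left their values at $u=0$, which makes them integrable. Testing with cut-off functions tending to $1$ then shows that the total mass of $q_v$ is at most $\|u_0\|_1+\|u(T)\|_1$. Finally, $|q_v|\le q_v+2|S|$.
\end{proof}

Splitting the integral defining $L$ into small and large jumps gives
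\begin{equation}\label{Lb}
\|Lg\|_1\lesssim\|g\|_1^{1-a/2}\|D^2g\|_1^{a/2},\qquad|L\rho_r(z)|\lesssim(r+|z|)^{-d-a}.
\end{equation}
In the same way, for fixed $\varphi\in C_c^\infty(B_R)$,
\begin{equation}\label{comm}
\|L(\varphi g)-\varphi Lg\|_1\lesssim\|g\|_1+\|\nabla g\|_{L^1(B_{R+1})}.
\end{equation}
These bounds are obvious for $a=2$. By the lower bound on $k$, the kernel $p_t$ of $e^{-tL}$ is the convolution of an isotropic $a$-stable density at time $ct$ with a probability measure. Together with \eqref{Lb}, this yields
\begin{equation}\label{heat}
\|D^jL^ip_t\|_1\lesssim t^{-i-j/a},\qquad i,j\ge0 .
\end{equation}

\section{Optimality of Estimates via Plane Waves}

\begin{prop}\label{p:opt}
Let $F\in C^1$, $\Phi\in W^{2,1}_{\rm loc}$ and $N,m\ge1$. Suppose that $I$ contains a right neighbourhood of $v_0$ on which, for some unit vector $\xi$,
\[
|(F'(v)-F'(v_0))\cdot\xi|\lesssim(v-v_0)^N,\qquad\Phi'(v)+\int_{v_0}^v|\Phi''|\lesssim(v-v_0)^{m-1}.
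\]
If the first norm in \eqref{main} is bounded on bounded sets of data, then
\[
\sigma_x\le\kappa_0:=\max\Big\{\frac1{N+1},\frac am\Big\}.
\]
If $F'(v_0)\cdot\xi\ne0$, the same holds for the second norm and $\sigma_t$. The analogous statement holds for left neighbourhoods.
\end{prop}
\begin{proof}
Let $\ell$ be small, $h:=\ell^{\kappa_0}$ and $b:=F'(v_0)$. Set
\[
u(t,x):=v_0\theta(x)+h\psi(x-tb),\qquad\psi(x):=\varphi(x)\big(1+\sin(\xi\cdot x/\ell)\big).
\]
Here $\varphi,\theta\in C_c^\infty(\R^d;[0,1])$ are fixed so that, for $t\in[0,T]$, we have $\varphi(\cdot-tb)=1$ on $\cO$ and $\theta=1$ near the support of $\varphi(\cdot-tb)$. Define $S$ by \eqref{eq}.

Where $\theta=1$, the convective part of $S$ is $(F'(u)-b)\cdot\nabla u=O(h^{N+1}/\ell+h)$. Elsewhere it does not depend on $\ell$. Next, $\Phi(u)=\Phi(v_0\theta)+g(\cdot-tb)$ with $g:=\Phi(v_0+h\psi)-\Phi(v_0)$. With $\Xi(v):=\int_{v_0}^v|\Phi''|$ we have
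\[
\int h^2|\Phi''(v_0+h\psi)||\nabla\psi|^2=-\int\Xi(v_0+h\psi)\,h\Delta\psi\lesssim h^m\ell^{-2}.
\]
Hence $\|g\|_1\lesssim h^m$ and $\|D^2g\|_1\lesssim h^m\ell^{-2}$, so that $\|Lg\|_1\lesssim h^m\ell^{-a}$. The same computation gives $L\Phi(v_0\theta)\in L^1$.

Thus $u$ is a strong solution, hence the entropy solution, and its data are bounded in $L^1$ as $\ell\to0$. On $\cO$ we have $u_I=v_0+h+h\sin(\xi\cdot(x-tb)/\ell)$. The norm of order $\sigma$ of this function in $x$ is at least $ch\ell^{-\sigma}$, and so is its norm in $t$ if $b\cdot\xi\neq0$.
\end{proof}

Adding a linear function to $F$ does not affect Assumption \ref{ass} and can be used to arrange $F'(v_0)\cdot\xi\ne0$. Hence a time exponent above $\kappa$ cannot be deduced from Assumption \ref{ass} either.

\section{An Interaction Estimate}\label{s:int}

\begin{prop}\label{p:int}
There is $C=C(d,L)$ such that every solution to \eqref{eq} satisfies, for all $y\in\R^d$,
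\[
\int_0^T\!\!\int_{\R^d}\cD_y\Phi(u)\dd x\dd t\le C|y|^aX,\qquad X:=\sup_{0\le r\le2}\big(\|\delta_{ry}u_0\|_1+\|\delta_{ry}S\|_1\big).
\]
\end{prop}
\begin{proof}
By Fatou's lemma it suffices to consider a regularized problem with smooth data. Write $g:=\Phi(u)$ and $y=\ell e$ with $|e|=1$. For any $Y$, the function $w=\delta_Yu$ satisfies $\int\1_{w>0}\dv\delta_YF(u)\dd x=0$, because $\delta_YF(u)$ is $w$ times a smooth vector field.

\emph{The case $a<2$.} Let $w:=\delta_yu$ and $W:=\delta_yg$. Multiply the equation for $w$ by $\1_{w>0}$ and discard the viscous term by Kato's inequality. This gives
\[
\int_0^T\!\!\int\1_{w>0}\,LW\dd x\dd t\le X .
\]
We have $W\ge0$ on $\{w>0\}$ and $W\le0$ on $\{w\le0\}$. By the symmetry of $k$,
\begin{align*}
\int\1_{w>0}\,LW\dd x&=\iint_{w(x)>0\ge w(x')}\big(W_+(x)+W_-(x')\big)k(x-x')\dd x\dd x'\\
&=\int_{w\le0}k*W_++\int_{w>0}k*W_-\ \ge\ \int\min\{k*W_+,k*W_-\}.
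\end{align*}
The first identity is clear for the kernels $k\1_{|z|>\eps}$. It follows for $k$ from $W\in W^{2,1}$ and monotone convergence.

Let $\varrho_0$ be the uniform probability density on $B_\ell$, and let $\varrho:=\frac12(\varrho_0+\varrho_0(\cdot+y))$. Then $k\ge c\ell^{-a}\varrho$ and $\varrho*W=\frac12\varrho_0*\delta_{2y}g$. The claim follows from
\[
2\int\min\{\varrho*W_+,\varrho*W_-\}=\|W\|_1-\|\varrho*W\|_1\ge\|\delta_yg\|_1-\tfrac12\|\delta_{2y}g\|_1=\tfrac12\int\cD_yg .
\]

\emph{The case $a=2$.} We include the viscosity in $\Phi$, so that $\Phi$ is strictly increasing. Let $H_\eps(s):=\min\{s_+/\eps,1\}$. Multiply the equation for $\delta_{re}u$ by $H_\eps(\delta_{re}g)$ and integrate in $t$, $x$ and $r\in(0,2\ell)$. Dominated convergence in the first order terms gives
\begin{equation}\label{loc}
\limsup_{\eps\to0}\int_0^{2\ell}\!\!\int_0^T\!\!\int H_\eps'(\delta_{re}g)|\nabla\delta_{re}g|^2\dd x\dd t\dd r\le2\ell X .
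\end{equation}
Fix $t$ and a line parallel to $e$, and write $g=g(s)$ on this line. Let $n(\lambda,\lambda')$ be the number of pairs $s<s'<s+2\ell$ with
\[
g(s)=\lambda,\qquad g(s')=\lambda',\qquad g'(s)g'(s')<0 .
\]
By the inverse function theorem, $n$ is lower semicontinuous. For slopes of opposite sign we have $|g'(s)-g'(s')|^2\ge4|g'(s)g'(s')|$. By the area formula, the line therefore contributes at least $4\iint H_\eps'(\lambda'-\lambda)n(\lambda,\lambda')\dd\lambda'\dd\lambda$ to the integral in \eqref{loc}. The lower limit of this expression is at least $4\int n(\lambda,\lambda)\dd\lambda$.

Let $\lambda$ be a regular value of $g$. The function $\cD_\ell\1_{g>\lambda}$ takes the values $0$ and $2$. For almost every $s_0$ at which it equals $2$, the point $s_0+\ell$ lies between two consecutive solutions of $g=\lambda$ in $(s_0,s_0+2\ell)$. Such a pair is counted by $n(\lambda,\lambda)$, and it accounts for a set of $s_0$ of measure at most $2\ell$. Hence $\int\cD_\ell\1_{g>\lambda}\dd s\le4\ell\,n(\lambda,\lambda)$. We integrate over $\lambda$, using Sard's lemma and \eqref{layer}, and then over all lines and times. By \eqref{loc} and Fatou's lemma, $\iint\cD_yg\le2\ell^2X$.
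\end{proof}

\section{Conservation Laws without Force}\label{s:hyp}

This section provides the hyperbolic ingredient. Its notation is independent of the rest of the paper.

\begin{prop}\label{p:hyp}
Let $F$ satisfy $(C_N)$ on $I$, and let $0<s<1/N$. Every entropy solution $w:B_1\subset\R^{1+d}\to I$ to $\partial_tw+\dv F(w)=0$ satisfies
\[
\|\delta_Yw\|_{L^1(B_{1/2})}\lesssim|Y|^s\qquad\text{for }|Y|\le\tf14 .
\]
\end{prop}

The equation is invariant under translations and dilations. By covering, it therefore suffices to prove such an estimate on any smaller ball and for small $Y$.

\subsection*{Normalization}
Let $n:=N+1$, and let $e_0,\dots,e_N$ be the standard basis of $\R^n$. Denote by $\cA_\Lambda$ the set of curves $A\in W^{n,\infty}_{\rm loc}(\R;\R^n)$ which satisfy
\[
A^{(N+1)}=\sum_{i=0}^Nc_iA^{(i)},\qquad A^{(i)}(0)=e_i\quad(0\le i\le N),
\]
for some scalar functions $c_i$ with $\|c_i\|_{L^\infty(\R)}\le\Lambda$. This set is compact in $C^N_{\rm loc}$. The only element of $\cA_0$ is the moment curve $\Gamma(v):=(v^i/i!)_{i=0}^N$.

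For $u:B_1\subset\R^n\to[-1,1]$ let
\[
\chi_u(z,v):=\1_{u(z)>v},\qquad\mu_v:=-\dv\int_v^\infty A(v')\chi_u(\cdot,v')\dd v' .
\]
We write $u\in\cE(A)$ if $u$ is an entropy solution with characteristic velocity $A$. This means that $\mu_v\ge0$ for all $v$, with equality for $v\le-1$. Then $A(v)\cdot\nabla\chi_u=\partial_v\mu_v$, and the measure $\mu:=\int\mu_v\dd v$ is bounded on compact sets, uniformly in $u$.

Proposition \ref{p:hyp} reduces to the same estimate for $\cE(A)$. Indeed, we may assume that $I=[-1,1]$. By $(C_N)$, the derivatives of $A_*:=(1,F')$ of orders $0,\dots,N$ span $\R^{1+d}$. Hence $A_*$ solves a differential equation of the above form on $I$, with continuous coefficients, which we extend by zero. For the corresponding $A\in\cA_\Lambda$ we have $A_*=\Pi A$ on $I$, where the linear map $\Pi$ with $\Pi e_i=A_*^{(i)}(0)$ is surjective. Thus $w\circ\Pi$ is an entropy solution with velocity $A$.

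The Wronskian of $A$ does not vanish. Therefore
\[
|\{v\in[-1,1]:|A(v)\cdot\zeta|\le\delta\}|\lesssim\delta^{1/N}
\]
uniformly for $|\zeta|=1$ and $A\in\cA_\Lambda$, see \cite[Section 2.3]{Sil19}. We use three known facts. The constants in the first two depend only on this sublevel bound and on the $C^1$ norm of $A$.
\begin{itemize}
\item[(F1)] \cite{LPT94} There is $\sigma\in(0,1]$ with $\|\delta_Yu\|_{L^1(K)}\lesssim|Y|^\sigma$ for compact $K\subset B_1$ and small $Y$. Hence the pairs $(A,u)$ with $A\in\cA_\Lambda$ and $u\in\cE(A)$ form a compact subset of $C^N_{\rm loc}\times L^1(B_1)$.
\item[(F2)] \cite{Sil19} There is $\vartheta>0$ with $\|(u-\lambda)_\pm\|_{L^\infty(B_{1/2})}\lesssim\|(u-\lambda)_\pm\|_{L^1(B_1)}^\vartheta$ for $|\lambda|\le1$. Consequently, if $u_j\to u$ in $L^1$ and $|u-v|\le h$ on an open set, then $|u_j-v|\le h+o(1)$ on its compact subsets.
\item[(F3)] \cite{Kru70} For two entropy solutions with velocity $A$, the distribution
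\[
\cK(u,w):=-\dv\int A(v)\chi_u(1-\chi_w)\dd v
\]
is a nonnegative measure on their common domain.
\end{itemize}

\subsection*{Planks}
For $|v|\le1$ and $0<h\le2$, define the invertible matrix $\Theta_{v,h}=\Theta^A_{v,h}$ by $\Theta_{v,h}e_i:=h^iA^{(i)}(v)$. The rescaled curve $A_{v,h}:=\Theta_{v,h}^{-1}A(v+h\,\cdot)$ belongs to $\cA_{2^Nh\Lambda}$, and
\begin{equation}\label{group}
\Theta^A_{v,h}\,\Theta^{A_{v,h}}_{v',\theta}=\Theta^A_{v+hv',\theta h}.
\end{equation}
It follows that there is $C_0\ge1$ such that
\begin{equation}\label{shape}
B_{h^N/C_0}\subset\Theta_{v,h}B_1\subset B_{C_0},\qquad\Theta_{v',h'}B_1\subset C_0\Theta_{v,h}B_1\quad\text{if }|v'-v|\le4h,\ h'\le4h .
\end{equation}

Let $B:=B_{1/8}$. For a Lebesgue point $z$ of $u$ and $0<\tau\le1$, the \emph{plank} of length $\tau$ and amplitude $h$ is
\[
P=P(z,\tau,h):=z+\tau\Theta_{u(z),h}B_1 .
\]
We denote by $\lambda P$ its dilate about $z$. The plank is \emph{admissible} if $P\subset B$ and $|u-u(z)|\le h$ almost everywhere in $P$. In this case
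\[
u_P(\zeta):=h^{-1}\big(u(z+\tau\Theta_{u(z),h}\zeta)-u(z)\big)
\]
belongs to $\cE(A_{u(z),h})$. By \eqref{group}, an admissible plank of $u_P$ with parameters $(\tau',\theta)$ corresponds to an admissible plank of $u$ with parameters $(\tau\tau',\theta h)$. On passing from $u_P$ to $u$, the masses of $\cK$ and $\mu$ are multiplied by
\begin{equation}\label{mass}
\frac{h|P|}{\tau|B_1|}\qquad\text{and}\qquad\frac{h^2|P|}{\tau|B_1|},
\end{equation}
respectively.

If two admissible planks of amplitude $h$ intersect, their central values differ by at most $2h$. Hence \eqref{shape} gives two covering properties for any family of admissible planks with common parameters.
\begin{itemize}
\item[(V1)] The union of the family has measure $\lesssim\sum_i|P_i|$, where $(P_i)$ is a maximal disjoint subfamily.
\item[(V2)] Let $c_0:=\frac1{8(1+C_0)}$, and let $(P_i)$ be a maximal subfamily for which the $c_0P_i$ are disjoint. It is finite and has bounded overlap, and the $\frac18P_i$ cover all centres of the family.
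\end{itemize}

Let $\tau_u(z,h)$ be the supremum of all $\tau$ for which $P(z,\tau,h)$ is admissible, and zero if there is none. For $p\in(0,1)$ set
\[
\cM_u(h):=\int_B\tau_u(z,h)^{-p}\dd z .
\]
Our aim is the bound $\cM_u(h)\lesssim h^{-\eps}$ for all $p<1$ and $\eps>0$.

\begin{lem}\label{l:nb}
Let $P=P(z,\tau,H)$ be admissible, $H\le4h$, and $\tau_u(z,2h)\le2\tau$. Then $\tau_u(\cdot,h)\le3C_0\tau$ almost everywhere in $P$.
\end{lem}
\begin{proof}
Otherwise there is a Lebesgue point $z'\in P$ with an admissible plank $P'=P(z',\tau',h)$, where $\tau'>3C_0\tau$. By \eqref{shape}, $P'$ contains $P(z,\tau'',2h)$ for some $\tau''>2\tau$. Since $|u-u(z)|\le2h$ in $P'$, the latter plank is admissible. This is a contradiction.
\end{proof}

\begin{lem}\label{l:zero}
There is $c>0$ with the following property. If $\mu=0$ in a ball $B'$, if $z\in B'$, and if $\tau\le c\dist(z,\partial B')$, then $|u-u(z)|\le h$ almost everywhere in $P(z,\tau,h)$, for every $h\le2$.
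\end{lem}
\begin{proof}
By \eqref{shape} it suffices to treat small $h$. We have $A(v)\cdot\nabla\chi_u(\cdot,v)=0$ in $B'$ for almost every $v$, and by right continuity for every $v$. The set $O_v$ of density points of $\{u>v\}$ is therefore invariant along segments in $B'$ parallel to $A(v)$. It grows as $v$ decreases.

Suppose that a Lebesgue point $z'\in P(z,\tau,h)$ satisfies $\pm(u(z')-u(z))>h$. Put $v_j:=u(z)\pm\frac{jh}{n+1}$ for $j=1,\dots,n$. Since $A_{u(z),h}$ is close to $\Gamma$, Vandermonde's determinant gives
\[
z'-z=\sum_js_jA(v_j),\qquad|s_j|\lesssim\tau .
\]
Start at that one of the points $z,z'$ where $u$ is larger, and run through these $n$ segments in the order of decreasing $v_j$. For small $c$ the path stays in $B'$. It ends at the other point, which therefore lies in $O_{\min v_j}$. But this is a Lebesgue point with value below $\min v_j$, a contradiction.
\end{proof}

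\begin{lem}\label{l:cont}
For every $h_0>0$ we have $|\{z\in B:\tau_u(z,h)<\tau\}|\le C(h_0,\Lambda)\tau$ for $h\in[h_0,2]$. In particular, $\cM_u(h)$ is bounded for such $h$. Moreover, if $(A_j,u_j)\to(A,u)$ as in {\rm(F1)}, then
\[
\limsup_j\cM_{u_j}(h)\le2^n\cM_u(h/2).
\]
\end{lem}
\begin{proof}
By Lemma \ref{l:zero} there is $c>0$ such that solutions with $\mu=0$ oscillate by at most $h_0/2$ in $B_{2c}$. By (F1) and (F2), there is then $\eta>0$ such that solutions with $\mu(B_1)\le\eta$ oscillate by at most $h_0$ in $B_c$. After rescaling, $\mu(B_R(z))\le\eta R^{n-1}$ with $R\le\frac14$ implies
\[
\tau_u(z,h)\gtrsim\min\{cR,\dist(z,\partial B)\}.
\]
Since $\int_B\mu(B_R(z))\dd z\lesssim R^n$, the hypothesis fails only on a set of measure $\lesssim R/\eta$. This proves the first claim.

For the second claim we may assume that $u_j(z)\to u(z)$ almost everywhere. Let $P=P(z,\tau,h/2)$ be admissible for $u$. For large $j$, the plank of $u_j$ with centre $z$, length $2^{-n}\tau$ and amplitude $h$ lies in $\frac34P$, and it is admissible by (F2). Thus $\liminf\tau_{u_j}(z,h)\ge2^{-n}\tau_u(z,h/2)$. By the first claim the functions $\tau_{u_j}(\cdot,h)^{-p}$ are uniformly integrable, and the assertion follows.
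\end{proof}

\subsection*{Induction on scales}
We call $\cC\subset\cE(\Gamma)$ \emph{coherent} if it is closed in $L^1(B_1)$ and $\sup_{w\in\cC}\cM_w(h)\lesssim h^{-\eps}$ for all $p<1$ and $\eps>0$. Given $\cC$ and $\eta>0$, an admissible plank $P$ is \emph{far} if the $L^1(B_1)$-distance from $u_P$ to $\cC$ is at least $\eta$. Let $V_u(\tau,h)$ be the measure of the union of the far planks with parameters $(\tau,h)$.

\begin{lem}\label{l:it}
Let $\cC$ be coherent, $A\in\cA_\Lambda$, $p\in(0,1)$ and $\eps>0$. There is $\eta>0$ with the following property. Suppose that $u\in\cE(A)$ satisfies
\[
V_u(\tau,h)\le K(\tau h^{-\gamma})^q\qquad(\tau\le1,\ h\le h_1)
\]
for some $K\ge1$, $\gamma\ge0$, $q>p$ and $h_1>0$. Then $\cM_u(h)\le CKh^{-p\gamma-\eps}$ for all $h\le2$, with $C$ independent of $u$ and $K$.
\end{lem}
\begin{proof}
Let $\theta\in(0,\frac14)$. By coherence, (F1) and Lemma \ref{l:cont}, there is $\eta=\eta(\theta)\le1$ such that
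\[
\cM_w(\theta)\le C_1\theta^{-\eps/2}\qquad\text{if }w\in\cE(\tilde A),\ \tilde A\in\cA_\eta,\ \dist(w,\cC)<\eta .
\]
Here $C_1$ does not depend on $\theta$. Without the condition on the distance, we still have $\cM_w(\theta)\le C_\theta$.

Let $h$ be so small that $2h\le\min\{h_1,1\}$ and $2^{N+1}h\Lambda\le\eta$. For each dyadic $\tau$, apply (V2) to the planks $P(z,\tau,2h)$ with $\tau<\tau_u(z,2h)\le2\tau$. Let $P_{\tau,i}$ be the selected planks. The sets $\frac18P_{\tau,i}$ cover almost all of $B$, and rescaling gives
\[
\cM_u(2\theta h)\lesssim\sum_{\tau,i}\tau^{-p}|P_{\tau,i}|\,\cM_{u_{P_{\tau,i}}}(\theta).
\]
By Lemma \ref{l:nb} and bounded overlap,
\[
\sum_{\tau,i}\tau^{-p}|P_{\tau,i}|\lesssim\sum_\tau\tau^{-p}|\{\tau_u(\cdot,h)\le3C_0\tau\}|\lesssim\cM_u(h).
\]
The same sum restricted to the far planks is $\lesssim\sum_\tau\tau^{-p}\min\{1,K(\tau h^{-\gamma})^q\}\lesssim Kh^{-p\gamma}$. Therefore
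\[
\cM_u(2\theta h)\le C_2\theta^{-\eps/2}\cM_u(h)+C_\theta'Kh^{-p\gamma},
\]
where $C_2$ does not depend on $\theta,K,\gamma,q,h_1$. Fix $\theta$ such that $C_2\theta^{-\eps/2}\le\frac12(2\theta)^{-\eps}$. Then $X(h):=h^{p\gamma+\eps}\cM_u(h)$ satisfies $X(2\theta h)\le\frac12X(h)+CK$ for small $h$. By Lemma \ref{l:cont}, $X$ is bounded away from $h=0$. The claim follows by iteration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:hyp}]
We prove the estimate together with the coherence of $\cE(\Gamma)$, by induction on $N$. For $N=0$ we have $\Gamma=1$. All solutions are then constant, and coherence is trivial. Let $N\ge1$, and assume that $\cE(\Gamma)$ is coherent for $N-1$. In Steps 1 to 4 we take $A=\Gamma$. The symbol $\eps$ stands for an arbitrarily small positive number.

\smallskip
\emph{Step 1: Solutions of bounded variation in $z_N$.} We claim that
\begin{equation}\label{s1}
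\cM_u(h)\lesssim\big(1+|\partial_Nu|(B)\big)h^{-\eps}\qquad\text{for }u\in\cE(\Gamma).
\end{equation}
Let $\cC_1$ consist of the solutions of the form $w(z)=w'(z')$, where $z'=(z_0,\dots,z_{N-1})$. The projection $z\mapsto z'$ maps $\Gamma$ and its planks onto those of the previous dimension. Hence
\[
\tau_w(z,h)\ge\min\{\tau_{w'}(z',h),\,c\dist(z,\partial B)\},
\]
and $\cC_1$ is coherent. By (F1), a plank which is far from $\cC_1$ satisfies $|\partial_Nu_P|(B_1)\ge c(\eta)>0$. Since $\Theta_{v,h}e_N=h^Ne_N$, this means that $|P|\lesssim\tau h^{N-1}|\partial_Nu|(P)$. By (V1) we obtain $V_u(\tau,h)\lesssim\tau|\partial_Nu|(B)$, and Lemma \ref{l:it} gives \eqref{s1}.

\smallskip
\emph{Step 2: Regularity of $\mu_v$ in $v$.} For $g:\R\to\R$, let $d_j(g)$ be the distance in $L^\infty([(j-4)h,(j+4)h])$ from $g$ to the affine functions. Define the seminorm $[g]_h:=\sum_{j\in\mathbb Z}d_j(g)$. We claim that, for $h\le1$ and small $r$,
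\begin{equation}\label{s2}
\int_{B_{1/16}}\big[v\mapsto\rho_r*\mu_v(z)\big]_h\dd z\lesssim\big(1+|\partial_Nu|(B)\big)h(hr)^{-\eps}.
\end{equation}

Let $H_0\in(hr/2,hr]$ be dyadic. For each Lebesgue point $z\in B_{1/10}$, take the smallest dyadic $H\in[H_0,2]$ for which $P(z,r,H)$ is admissible. It exists because $H=2$ qualifies. Apply (V2) for each amplitude separately. We obtain finitely many planks $P_i$, with amplitudes $H_i$, central values $v_i$ and matrices $\Theta_i$. The closures of the $\frac18P_i$ cover a dense subset of $B_{1/10}$, and hence all of it. For $H>H_0$, minimality and Lemma \ref{l:nb} give
\begin{equation}\label{count}
\sum_{H_i=H}|P_i|\lesssim|\{\tau_u(\cdot,H/4)\le3C_0r\}|\lesssim r^p\cM_u(H/4).
\end{equation}
For $H=H_0$ this sum is $\lesssim1$.

Order the planks by decreasing amplitude. Let $\phi_i$ be the affine image of a fixed bump function, with $0\le\phi_i\le1$, support in $P_i$, and $\phi_i=1$ on $\frac14P_i$. The functions $\psi_i:=\phi_i\prod_{j<i}(1-\phi_j)$ add up to $1$ on $B_{1/10}$. If $j<i$ and $P_j$ meets $P_i$, then $\Theta_iB_1\subset C_0\Theta_jB_1$ by \eqref{shape}. Since the overlap is bounded for each amplitude,
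\[
|\Theta_i^\top\nabla\psi_i|\lesssim r^{-1}\log(1/H_0).
\]

Put $\phi:=\psi_i\,\rho_r(z-\cdot)$ and $g_{i,z}(v):=\int\phi\dd\mu_v$. This function of $v$ is supported in $[v_i-H_i,v_i+H_i]$, and
\[
g_{i,z}'(v)=-\int_{P_i}\Gamma\Big(\frac{v-v_i}{H_i}\Big)\cdot\Theta_i^\top\nabla\phi\ \1_{u>v}\dd z' .
\]
On $|v-v_i|\le2H_i$, the variation in $v$ of the integrand is $\lesssim|\Theta_i^\top\nabla\phi|$. Hence
\[
\Var g_{i,z}'\lesssim r^{-n-1}|P_i|\log(1/H_0).
\]
We always have $[g]_h\lesssim h\Var g'$. If $g$ is supported in an interval of length $2H_0$, then also $[g]_h\lesssim\|g\|_\infty\lesssim H_0\Var g'$. Finally, $g_{i,z}=0$ unless $z$ lies in a certain ball of radius $\lesssim r$. The left-hand side of \eqref{s2} is therefore bounded by a constant times
\[
r^{-1}\log(1/H_0)\Big(H_0+h\sum_{H_i>H_0}|P_i|\Big).
\]
Now \eqref{s2} follows from \eqref{count} and \eqref{s1} with $p$ close to $1$.

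\smallskip
\emph{Step 3: Rearrangement.} Let $\cN$ be the set of all $u\in\cE(\Gamma)$ such that
\[
\cK\big(u,u(\cdot+ye_N)\big)=0\quad\text{in }B_1\cap(B_1-ye_N),\text{ for all }y\in\R .
\]
This set is closed. Let $u\in\cN$, and let $\pi$ be the uniform probability measure on $[-\frac14,\frac14]e_N$. In $B_{3/4}$ we set
\[
f:=\pi*\chi_u,\qquad f_r:=\rho_r*f,\qquad M_r(\cdot,v):=\rho_r*\pi*\mu_v,\qquad\nu_r:=-\partial_vf_r .
\]
For each $z$, $\nu_r$ is a probability measure in $v$. The function $M_r\ge0$ is Lipschitz and compactly supported in $v$, and $\partial_vM_r=\Gamma\cdot\nabla f_r$. Integration by parts in $v$ gives
\[
-\dv\int\Gamma f_r(1-f_r)\dd v=2\int M_r\dd\nu_r .
\]
On the other hand, $-\dv\int\Gamma f(1-f)\dd v$ is an average of the measures $\cK$ between two translates of $u$ in the direction $e_N$, and so it vanishes. We subtract the two identities, test with a cut-off function, and use (F1). For compact $K\subset B_{3/4}$ and small $r$, this yields
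\begin{equation}\label{compl}
\int_K\int M_r\dd\nu_r\dd z\lesssim r^\sigma .
\end{equation}

Let $\beta$ be smooth and nondecreasing with $\beta(0)=0$. Then
\[
-\dv\int_v^\infty\Gamma\beta(f_r)\dd v'=\beta'(f_r(\cdot,v))M_r(\cdot,v)+O\Big(\|\beta''\|_\infty\int M_r\dd\nu_r\Big).
\]
By \eqref{compl}, the distribution $-\dv\int_v^\infty\Gamma\beta(f)\dd v'$ is nonnegative, and it vanishes for $v\le-1$. For $\lambda\in(0,1)$, define $U^\lambda$ by $\chi_{U^\lambda}=\1_{f>\lambda}$. Letting $\beta\to\1_{(\lambda,\infty)}$, we see that $U^\lambda$ is an entropy solution in $B_{3/4}$.

By the choice of $\pi$,
\[
\int_0^1|\delta_{ye_N}U^\lambda|\dd\lambda=\int|\delta_{ye_N}f|\dd v\lesssim|y| .
\]
Fatou's lemma gives $\int_0^1|\partial_NU^\lambda|(B_{1/2})\dd\lambda\lesssim1$. Since $f=\int_0^1\chi_{U^\lambda}\dd\lambda$, the measure $\pi*\mu_v$ is the average of the corresponding measures of the $U^\lambda$. We apply \eqref{s2} to $U^\lambda$ on finitely many balls of radius $\frac14$ and average in $\lambda$. This yields
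\begin{equation}\label{s3}
\int_{B_{1/3}}[M_r(z,\cdot)]_h\dd z\lesssim h(hr)^{-\eps}.
\end{equation}

\smallskip
\emph{Step 4: The set $\cN$ is coherent.} Let $u\in\cN$ and $\tau,h\le1$. Let $Z$ be the union of the sets $\frac12P$ over all admissible planks with parameters $(\tau,h)$. We first show that
\begin{equation}\label{s4}
\mu(Z)\lesssim h^2(\tau h)^{-\eps}.
\end{equation}
Set $\ell:=\tau h^N/(4C_0)$ and $r:=c(h\ell)^{1/\sigma}$, with $c\le\frac14$ small. If $z_0\in\frac12P$, then $B_\ell(z_0)\subset P$. Moreover, $\mu_v$ vanishes in $P$ unless $v$ is within $h$ of the central value of $P$, and for such $v$ we have $|u-v|\le2h$ in $B_\ell(z_0)$. Consider any point $z=z_0+ye_N+Y$ with $|y|\le\frac18$ and $|Y|\le r$. The measure $\nu_r(z)$ is the distribution of the values of $u$ under $\rho_r*\pi$ centred at $z$, which gives mass at least $\ell$ to $B_\ell(z_0)$. Hence $(z,v)$ belongs to
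\[
G:=\{(z,v)\in B_{1/3}\times\R:\ \nu_r(z)([v-2h,v+2h])\ge\ell\}.
\]
Since $\pi$ gives mass $\frac12$ to $|y|\le\frac18$, it follows that $\mu(Z)\le2\iint_GM_r\dd v\dd z$.

Fix $z$, and write $g:=M_r(z,\cdot)$ and $W_j:=[(j-3)h,(j+3)h]$. On $[(j-4)h,(j+4)h]$ there is an affine function between $g$ and $g+2d_j(g)$. It is nonnegative there, so its maximum on $W_j$ is at most seven times its minimum on $W_j$. Thus
\[
\max_{W_j}g\le7\min_{W_j}g+14d_j(g).
\]
If $(z,v)\in G$ and $|v-jh|\le h$, then $\nu_r(W_j)\ge\ell$, and therefore $\min_{W_j}g\le\ell^{-1}\int_{W_j}g\dd\nu_r$. Summing over $j$, we find
\[
\int\1_G(z,v)g(v)\dd v\lesssim h[g]_h+h\ell^{-1}\int g\dd\nu_r .
\]
Now \eqref{s4} follows from \eqref{s3}, \eqref{compl} and the choice of $r$.

Let $\cC_0$ be the set of solutions with $\mu=0$ in $B_{1/2}$. It is coherent by Lemma \ref{l:zero}. By (F1) and \eqref{mass}, a plank which is far from $\cC_0$ satisfies $|P|\lesssim\tau h^{-2}\mu(\frac12P)$. Hence $V_u(\tau,h)\lesssim\tau(\tau h)^{-\eps}$ by (V1) and \eqref{s4}. Lemma \ref{l:it} shows that $\cN$ is coherent.

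\smallskip
\emph{Step 5: General solutions.} Fix $A\in\cA_\Lambda$. Suppose that, for some $s\in[0,1/N]$,
\begin{equation}\label{mod}
\|\delta_Yu\|_{L^1(B_{1/2})}\lesssim|Y|^s\qquad\text{for all }u\in\cE(A),\ |Y|\le\tfrac14 .
\end{equation}
This is true for $s=0$. Testing (F3) with a cut-off function gives $\cK(u,u(\cdot+Y))(B)\lesssim|Y|^s$.

We claim that there is $R>0$ such that, for $h\le h_1(\eta)$, every plank which is far from $\cN$ satisfies
\begin{equation}\label{far}
\sum_{i=0}^N\int_{-R}^R\cK\big(u,u(\cdot+y\tau h^Ne_i)\big)(P)\dd y\ge c(\eta)\frac{h|P|}\tau .
\end{equation}
For every $|v|\le1$ there is an index $i$ such that the last component $b$ of $\Theta_{v,1}^{-1}e_i$ satisfies $|b|\ge c_1>0$. Set $R:=2/c_1$. For this $i$, the translation in \eqref{far} corresponds to the translation of $u_P$ by
\[
yh^N\Theta_{v,h}^{-1}e_i=y\big(be_N+O(h)\big).
\]
Suppose that the claim is false. By (F1) and \eqref{mass}, there is a sequence of solutions and far planks with $h\to0$, $b\to b_*$ and $u_P\to w\in\cE(\Gamma)$, along which the rescaled left-hand side of \eqref{far} tends to zero. Then $\cK(w,w(\cdot+yb_*e_N))=0$ for almost every $|y|\le R$, and by continuity for every such $y$. Since $R|b_*|\ge2$, this means that $w\in\cN$. But the planks were far from $\cN$, a contradiction.

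From \eqref{far} and (V1) we obtain
\[
V_u(\tau,h)\lesssim\frac\tau h(\tau h^N)^s=(\tau h^{-\gamma})^{1+s},\qquad\gamma:=\frac{1-Ns}{1+s}.
\]
By Lemma \ref{l:it}, $\cM_u(h)\lesssim h^{-p\gamma-\eps}$. By \eqref{shape}, for almost every $z\in B$ the inequality $|\delta_Yu(z)|>h$ implies $\tau_u(z,h)\le C_0|Y|h^{-N}$. Therefore
\[
|\{z\in B:|\delta_Yu|>h\}|\lesssim\big(|Y|h^{-N-\gamma}\big)^ph^{-\eps}.
\]
We integrate this over $h\ge|Y|^{1/(N+\gamma)}$, use the trivial bound for smaller $h$, and take $p$ close to $1$. This proves \eqref{mod} with every exponent smaller than
\[
\frac1{N+\gamma}=\frac{1+s}{N+1}.
\]
The iterates of $s\mapsto\frac{1+s}{N+1}$ converge to $\frac1N$, so \eqref{mod} holds for every $s<\frac1N$. Since $\gamma\to0$ as $s\to\frac1N$, the set $\cE(\Gamma)$ is coherent. This completes the induction.
\end{proof}

\section{Application to Parabolic-Hyperbolic Equations}\label{s:app}

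We now combine Propositions \ref{p:int} and \ref{p:hyp}. At a given length scale, the values where $\Phi'$ is large will be controlled by a coarser scale, and the remaining values by a finer one.

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{contr} and lower semicontinuity we may assume that the data are smooth. Up to a constant, $u_I$ is the sum of the truncations to the pieces in Assumption \ref{ass}. We may therefore assume that $I$ is a single piece. Then the subsets $\{\Phi'\le\delta\}$ and $\{\Phi'>\delta\}$ of $I$ are intervals, which we identify with their closures. Terms belonging to an empty interval are omitted.

Let $\varpi(x):=e^{-|x|}$, and set
\[
\|g\|_\varpi:=\int|g|\varpi\dd x,\qquad\Omega(y;g):=\int_0^T\|\delta_yg(t)\|_\varpi\dd t,\qquad\Omega_*(\ell):=\sup_{|y|\le\ell}\Omega(y;u_I).
\]
Clearly $\Omega_*\lesssim1$. By \eqref{contr} we also have $\Omega_*(\ell)=O(\ell)$, with a constant that depends on the smooth data.

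\smallskip
\emph{Step 1: Values with diffusion.} Since $\varpi(x-y)\ge e^{-|y|}\varpi(x)$,
\[
2e^{-|y|}\Omega(y;g)\le\Omega(2y;g)+\iint\varpi\,\cD_yg .
\]
Let $K=2^i$ and $K|y|\le2$. By iteration,
\begin{equation}\label{dy}
\Omega(y;g)\lesssim K^{-1}\Omega(Ky;g)+\sum_{j<i}2^{-j}\iint\varpi\,\cD_{2^jy}g .
\end{equation}
Proposition \ref{p:int} gives $\iint\cD_y\Phi(u)\lesssim\sE|y|^a$. We draw three conclusions from this, \eqref{layer} and \eqref{dy}.

First, for $J':=\{\Phi'>\delta\}$ we have $\cD_yu_{J'}\le\delta^{-1}\cD_y\Phi(u)$. Hence, for $|y|\le\ell$ and $K\ell\le1$,
\begin{equation}\label{high}
\Omega(y;u_{J'})\lesssim K^{-1}\Omega_*(K\ell)+\sE\,\delta^{-1}(K\ell)^a .
\end{equation}
Second, if $a\le1$, the choice $1\le K|y|\le2$ gives, for small $\eps>0$,
\begin{equation}\label{phi}
\Omega(y;\Phi(u_I))\lesssim\sE\min\{|y|,1\}^{a-\eps}.
\end{equation}
Third, under $(D_m)$ we have
\[
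\iint\varpi\,\cD_yu_I\lesssim\inf_{\delta>0}\big(\delta^{\frac1{m-1}}+\sE\delta^{-1}|y|^a\big)\lesssim\sE|y|^{a/m}.
\]
Thus, under $(D_m)$,
\begin{equation}\label{space}
\Omega_*(\ell)\lesssim\sE\,\ell^\sigma\qquad\text{for }\ell\le1\text{ and }0<\sigma<\min\{\kappa,1\}.
\end{equation}
If $\kappa>1$, the same argument gives \eqref{space} with $\sigma=1$.

\smallskip
\emph{Step 2: Values with little diffusion.} Assume $(C_N)$, and let $r,\tau\in(0,1]$ and $J:=\{\Phi'\le r^a/\tau\}=[v_1,v_2]$. We show that, for $|y|\le1$, $s<1/N$ and $\eps>0$,
\begin{equation}\label{low}
\Omega(y;u_J)\lesssim(|y|/\tau)^s+\Omega_*(r)+\sE\,\tau r^{-\eps}.
\end{equation}
For $v\in J$ we have
\[
|u_J-v|=2(u-v)_+-(u-v_1)_+-(u-v_2)_++v-v_1 .
\]
By Lemma \ref{l:q}, therefore,
\begin{equation}\label{kr}
\partial_t|u_J-v|+\dv\big[\operatorname{sgn}(u_J-v)(F(u_J)-F(v))\big]+L|\Phi(u_J)-\Phi(v)|\le Q .
\end{equation}
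Here $Q:=2|S|+|q_{v_1}|+|q_{v_2}|$ does not depend on $v$, and $\|Q\|_1\le8\sE$.

Fix $t\in(\tau,T)$ and put $t_0:=t-\tau$. Let $w$ be the entropy solution to $\partial_tw+\dv F(w)=0$ with $w(t_0)=u_J(t_0)$. It takes values in $J$. We double variables between \eqref{kr} and the entropy inequalities for $w$, with the spatial test function $\rho_r(x-x')\varpi(x')$, where $x'$ is the variable of $w$. The convective terms cancel, except for a bounded term containing $\nabla\varpi$. Since $\int L\rho_r=0$, the diffusive term satisfies, for every $v$,
\[
\Big|\int|\Phi(u_J(x))-\Phi(v)|\,L\rho_r(x-x')\dd x\Big|\le\int|\delta_z\Phi(u_J)(x')|\,|L\rho_r(z)|\dd z .
\]
Both $u_J$ and $w$ are continuous in time with respect to $\|\cdot\|_\varpi$, so the mollification in time can be removed. We obtain
\begin{align}\label{kuz}
\|u_J(t)-w(t)\|_\varpi&\lesssim\int\rho_r(z)\big(\|\delta_zu_J(t_0)\|_\varpi+\|\delta_zu_J(t)\|_\varpi\big)\dd z+\tau+Q([t_0,t]\times\R^d)\\
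&\quad+\int_{t_0}^t\!\int\|\delta_z\Phi(u_J(t'))\|_\varpi|L\rho_r(z)|\dd z\dd t' .\notag
\end{align}

Cover the slab $[t_0+\frac\tau4,t_0+\frac\tau2]\times\R^d$ by boundedly overlapping balls of radius $\tau/8$ centred in it, and apply Proposition \ref{p:hyp} on their doubles. This gives a time $t'$ in the slab with $\|\delta_yw(t')\|_\varpi\lesssim(|y|/\tau)^s$. For $|y|>\tau/16$ this bound is trivial. Kruzhkov's inequality with the weight $\varpi$ carries it from $t'$ to $t$. Hence
\[
\|\delta_yu_J(t)\|_\varpi\lesssim(|y|/\tau)^s+\|u_J(t)-w(t)\|_\varpi .
\]
We insert \eqref{kuz} and integrate over $t\in(\tau,T)$. The times $t\le\tau$ contribute at most $C\tau$. Using \eqref{Lb}, we arrive at
\[
\Omega(y;u_J)\lesssim(|y|/\tau)^s+\Omega_*(r)+\sE\tau+\tau\int\frac{\Omega(z;\Phi(u_J))}{(r+|z|)^{d+a}}\dd z .
\]
If $a\le1$, the last term is $\lesssim\sE\tau r^{-\eps}$ by \eqref{phi}. If $a>1$, the triangle inequality and the definition of $J$ give
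\[
\tau\,\Omega(z;\Phi(u_J))\lesssim r^a(1+|z|/r)\,\Omega_*(r)\qquad\text{for }|z|\le1,
\]
so that the last term is $\lesssim\Omega_*(r)+\tau$. This proves \eqref{low}.

\smallskip
\emph{Step 3: Absorption.} Assume $(C_N)$, and let $0<\sigma<\frac1{N+1}$. Given $K=2^i$ and $\ell\le1/K$, choose
\[
\tau:=\ell^{\frac1{N+1}},\qquad r:=\ell/K,\qquad\delta:=r^a/\tau .
\]
Then $\delta^{-1}(K\ell)^a=K^{2a}\tau$ and $(\ell/\tau)^s=\tau^{Ns}$. We add \eqref{high} and \eqref{low}, with $s$ close to $1/N$ and $\eps$ small. This gives
\[
\Omega_*(\ell)\le CK^{-1}\Omega_*(K\ell)+C\,\Omega_*(\ell/K)+C_K\sE\,\ell^\sigma,
\]
where $C$ does not depend on $K$. The number $X:=\sup_{\ell\le1}\ell^{-\sigma}\Omega_*(\ell)$ is finite because the data are smooth. Using $\Omega_*\lesssim1$ for $\ell>1/K$, we find
\[
X\le C(K^{\sigma-1}+K^{-\sigma})X+C_K\sE .
\]
For large $K$ the first term can be absorbed. Thus \eqref{space} holds under $(C_N)$ as well. This proves the spatial estimate for all $\sigma_x<\min\{\kappa,1\}$.

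\smallskip
\emph{Step 4: A representation formula.} Let $\chi:=\1_{u>v}-\1_{0>v}$, so that $\int_I\chi\dd v$ equals $u_I$ up to a constant. Fix $\varphi\in C_c^\infty(\R^d)$ with $\varphi=1$ on $\cO$. For $r\le1$, put
\[
f:=\1_{(0,T)}(t)\,\varphi\,(\rho_r*_x\chi),\qquad R_J:=\int_J\big(\partial_t+1+\Phi'(v)L\big)f\dd v,
\]
where $J=[v_1,v_2]\subset I$. By Lemma \ref{l:q},
\[
\int_J(\partial_t+\Phi'L)\chi\dd v=q_{v_2}-q_{v_1}-\int_JF'\cdot\nabla\chi\dd v\qquad\text{in }(0,T)\times\R^d .
\]
By \eqref{layer} we also have $\int_I\int_0^T\|\nabla\rho_r*\chi\|_\varpi\dd t\dd v\lesssim\Omega_*(r)/r$. The commutator with $\varphi$ is controlled by \eqref{comm}, and the jumps at $t=0$ and $t=T$ have bounded mass. Hence $R_J$ is a measure on $\R^{1+d}$ with
\begin{equation}\label{R}
\|R_J\|_1\lesssim\mathsf R:=\sE+\Omega_*(r)/r .
\end{equation}

Let $G_b(t,x):=\1_{t>0}e^{-t}p_{bt}(x)$ be the fundamental solution of $\partial_t+1+bL$, and let $J_b:=\{\Phi'>b\}$. For $v\in J_\delta$, write $G_{\Phi'(v)}=G_\delta+\int_\delta^{\Phi'(v)}\partial_bG_b\dd b$. Taking Fourier transforms in $(t,x)$ and using Fubini's theorem, we obtain
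\begin{equation}\label{rep}
\int_{J_\delta}f\dd v=G_\delta*R_{J_\delta}+\int_\delta^{\sup_I\Phi'}(b\,\partial_bG_b)*R_{J_b}\,\frac{\mathrm db}b .
\end{equation}
Let $H$ stand for $G_b$ or $b\,\partial_bG_b$. By \eqref{heat}, for $t>0$,
\[
\|H(t)\|_1\lesssim e^{-t},\qquad\|\partial_tH(t)\|_1\lesssim e^{-t}(1+t^{-1}),\qquad\|D^2H(t)\|_1\lesssim e^{-t}(bt)^{-2/a}.
\]
Denote by $\delta^t_\theta$ the difference in time with step $\theta\le\frac12$. For every $\beta\in(0,1)$ it follows that
\begin{equation}\label{H}
\|\delta^t_\theta H\|_{L^1_{t,x}}\lesssim\theta^\beta,\qquad\|\delta_y\delta_yH\|_{L^1_{t,x}}\lesssim(|y|^a/b)^\beta .
\end{equation}

\smallskip
\emph{Step 5: Regularity in time.} Let $\sigma_t<\sigma<\min\{\kappa,1\}$, and choose $r:=\theta$ and $\delta:=\theta^a$. By \eqref{space}, $\mathsf R\lesssim\sE\theta^{\sigma-1}$. From \eqref{R}, \eqref{rep} and \eqref{H},
\[
\Big\|\delta_\theta^t\int_{J_\delta}f\dd v\Big\|_1\lesssim\theta^\beta\log(1/\theta)\,\mathsf R .
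\]
On $J:=\{\Phi'\le\delta\}$ we have $\Phi'\|Lf\|_{L^1_{t,x}}\lesssim\delta r^{-a}=1$ by \eqref{Lb}. Hence $\|\partial_t\int_Jf\dd v\|_1\lesssim\mathsf R$ by \eqref{R}. Finally, $\int_If\dd v$ differs from $\varphi\int_I\chi\dd v$ by at most $C\Omega_*(r)$ in $L^1((0,T)\times\R^d)$. Altogether,
\[
\|\delta_\theta^tu_I\|_{L^1((0,T-\theta)\times\cO)}\lesssim\sE\,\theta^{\sigma+\beta-1}\log(1/\theta).
\]
For $\beta$ close to $1$ this gives the estimate in time.

\smallskip
\emph{Step 6: More than one derivative in space.} If $\kappa>1$, then $(D_m)$ holds with $m<a$, and \eqref{space} holds with $\sigma=1$. Thus $\mathsf R\lesssim\sE$, uniformly in $r$. We use \eqref{rep} and \eqref{H} on $J_\delta$, and $(D_m)$ on its complement. Letting $r\to0$, we obtain
\[
\Big\|\delta_y\delta_y\Big(\varphi\int_I\chi\dd v\Big)\Big\|_{L^1_{t,x}}\lesssim\delta^{\frac1{m-1}}+\sE(|y|^a/\delta)^\beta .
\]
For $|y|\le1$ and $\delta=|y|^{a(m-1)/m}$, the right-hand side is $\lesssim\sE|y|^{\beta a/m}$. Since $\beta<1$ is arbitrary and $a/m<2$, the spatial estimate follows for all $\sigma_x<a/m$.
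\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
Every $v\in I$ has a left and a right neighbourhood on which $\Phi'$ is monotone. If they are small enough, $(C_{N(v)})$ holds on them when $N(v)<\infty$. Likewise $(D_{m(v)})$ holds when $1<m(v)<\infty$, and $(D_m)$ holds for every $m>1$ when $m(v)=1$. If $\kappa_*>0$, compactness therefore gives Assumption \ref{ass} with $\kappa$ arbitrarily close to $\kappa_*$, and Theorem \ref{t:main} applies.

Conversely, let $v_0$ attain the minimum, and take finite integers $N\le N(v_0)$ and $m\le m(v_0)$. There is a unit vector $\xi$ orthogonal to $F''(v_0),\dots,F^{(N)}(v_0)$. By Taylor's formula, Proposition \ref{p:opt} applies with these $N$ and $m$. Taking them as large as possible, or letting them tend to infinity, proves the second claim.
\end{proof}

\section{Smoothing into $BV$}

\begin{proof}[Proof of Theorem \ref{t:bv}]
Let $\omega(\ell,t):=\sup_{|y|\le\ell}\|\delta_yu(t)\|_1$. By \eqref{contr}, each $\|\delta_yu(t)\|_1$ is nonincreasing in $t$. Since $\Phi'\ge1$, \eqref{layer} gives
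\[
2\|\delta_yu\|_1-\|\delta_{2y}u\|_1\le\int\cD_y\Phi(u)\dd x .
\]
We apply Proposition \ref{p:int} on the time interval $(t',t'+\theta)$ and obtain
\[
\frac{\omega(\ell,t'+\theta)}\ell\le\Big(1+\frac{C\ell^a}\theta\Big)\frac{\omega(2\ell,t')}{2\ell}.
\]
Fix $t>0$. Let $\ell_j:=2^{-j}t^{1/a}$ and $\theta_j:=c\,2^{-ja/2}t$, where $c=c(a)$ is such that $\sum_{j\ge1}\theta_j=t$. Applying the last inequality on consecutive intervals of lengths $\theta_1,\dots,\theta_i$ gives
\[
\frac{\omega(\ell_i,t)}{\ell_i}\le\prod_{j\ge1}\big(1+C2^{-ja/2}\big)\,\frac{\omega(\ell_0,0)}{\ell_0}\le Ct^{-1/a}\|u_0\|_1 .
\]
The bound is uniform in $i$, and the theorem follows as $i\to\infty$.
\end{proof}

\end{document}
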